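\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\End}{\mathrm{End}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Representations of the vertex operator algebra $V^G$\\[3pt]
for a reductive group $G$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
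Let $V$ be a simple vertex operator algebra of CFT type and $G$ a reductive
group of automorphisms of $V$. We prove that every irreducible ordinary module
for the fixed point subalgebra $V^G$ is contained in an irreducible weak
$g$-twisted $V$-module, for an element $g\in G$ which is unique up to
conjugacy. We also identify the category of grading restricted $V^G$-modules
with a category of $G$-equivariant families of twisted $V$-modules.
\end{abstract}

\section{Introduction}

Let $G$ be a group of automorphisms of a vertex operator algebra $V$. For
$g\in G$, every $g$-twisted $V$-module is an untwisted module for the fixed
point subalgebra $V^G$. Orbifold theory [DVVV] predicts that all irreducible
$V^G$-modules are found in this way. In this paper we prove the prediction for
every simple vertex operator algebra of CFT type and every reductive group.
Each irreducible ordinary $V^G$-module $M$ is a submodule of an irreducible
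weak $g$-twisted $V$-module, and $M$ determines the conjugacy class of $g$. If
$g$ is semisimple, the action on $M$ extends to the fixed points of the
centralizer of $g$ (Theorem \ref{main}). The whole category of grading
restricted $V^G$-modules is equivalent to a category of equivariant families
of twisted $V$-modules parametrized by $G$ (Theorem \ref{equiv}). We do not
assume that $V$ is rational, $C_2$-cofinite or finitely generated.

Early cases of the prediction were settled by computing Zhu's algebra. Dong and
Nagatomo [DN2] treated $V_L^+$ for a lattice $L$ of rank one, and Abe and Dong
[AD] treated all positive definite even lattices. For a general finite group,
Dong, Ren and Xu [DRX] proved the prediction under hypotheses which include
rationality and $C_2$-cofiniteness of $V^G$. McRae [Mc2] obtained an
equivalence of categories under the assumption that $V^G$ has a vertex tensor
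category of modules. Following [Mi], [CM] and [Mc3], Riesen [R] has recently
shown that $C_2$-cofiniteness and strong rationality pass from $V$ to $V^G$ for
all finite $G$. This gives McRae's equivalence for all simple $C_2$-cofinite
$V$ of CFT type.

Our interest is in groups of positive dimension, which have been part of the
subject from its beginning. The algebra $M(1)^+$, whose modules were classified
in [DN1] and used in [DN2], consists of the fixed points of $V_L$ under
$O_2(\C)$. The Virasoro algebra of central charge $1$ consists of the fixed
points of $V_{A_1}$ under $SO_3(\C)$. The singlet algebras [A] and the algebras
$W_N$ of central charge $N-1$ [FKRW] are of the same kind. In each example the
irreducible modules were found by a separate calculation. The expected general
picture appears as the continuous orbifold of [GS] and in the work of Feigin
and Lentner on twisting by $G$-connections [FL]. The general theorems known to
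us concern the untwisted sector: the decomposition of $V$ as a $V^G$-module
[DLM1], and the tensor products of its summands [Mc1].

The methods used for finite groups are not available here. If $G$ is infinite,
then $V^G$ has infinitely many irreducible modules, so it is neither rational
nor $C_2$-cofinite. The element $g$ varies continuously with $M$, and it has to
be recovered from $M$ before any twisted module can be written down.

Our strategy is to find $g$ as the monodromy of a differential equation. A
$V^G$-module assigns a formal power series to each $G$-invariant product of
fields of $V$. We add an invariant collection of auxiliary fields to the
product. By Cramer's rule, a chosen field is then paired invariantly with one
of the auxiliary fields, and such a pair behaves like a field of $V^G$. This
yields a differential equation with constant coefficients in $\log z$. Its
solutions generate a $V$-module with multivalued vertex operators, and a second
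use of Cramer's rule shows that the monodromy comes from $G$. Two ideas are
taken from Riesen's work [R] on $C_2$-algebras: an invariant group of fields
gives a differential equation, and auxiliary pairs of fields can be inserted
and later contracted to the vacuum. His tensor identities are sums over a
finite group, and Cramer's rule replaces them. The construction of a module
from correlation functions follows the approach of [GG] and [L2].

We do not treat admissible $V^G$-modules whose homogeneous subspaces are
infinite dimensional. In general we also make no claim that the twisted modules
we construct have a grading bounded below. For lattice vertex operator algebras
they are obtained explicitly from ordinary twisted modules
(Corollary \ref{inner}).

Section 2 contains the definitions and the tensor identity. In Section 3 we
determine the monodromy of a module on which $V^G$ is single valued. Section 4
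is the main part of the proof. There we derive the differential equations and
construct such a module from a $V^G$-module. The equivalence of categories and
the classification are proved in Section 5.

\section{Preliminaries}

We first define twisted modules for automorphisms of arbitrary order. We then
collect the properties of the action of $G$ on $V$ which will be needed.

Throughout, $V=\bigoplus_{n\ge0}V_n$ is a simple vertex operator algebra with
$V_0=\C\1$, and $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. The group $G$ is a reductive
algebraic group over $\C$, not necessarily connected, which acts faithfully and
rationally on $V$ by automorphisms. We set $B=V^G$ and write $\cO(G)$ for the
ring of regular functions on $G$. A $B$-module is \emph{grading restricted} if
it is an admissible module $M=\bigoplus_{n\ge0}M(n)$ in the sense of [DLM2] and
$\dim M(n)<\infty$ for all $n$. Irreducible ordinary modules are grading
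restricted.

\subsection{Twisted modules}

For a vector space $W$, let $W\{z_1,\dots,z_n\}$ be the span of the formal
series
\[
z_1^{s_1}\cdots z_n^{s_n}(\log z_1)^{k_1}\cdots(\log z_n)^{k_n}f,
\qquad s_i\in\C,\ k_i\in\N,\ f\in W[[z_1,\dots,z_n]],
\]
where $\N=\{0,1,2,\dots\}$. Put $D_i=z_i\partial/\partial z_i$. The monodromy
operator $\mu_i$ sends $z_i^s$ to $e^{2\pi\sqrt{-1}s}z_i^s$ and $\log z_i$ to
$\log z_i+2\pi\sqrt{-1}$. In one variable we write $\mu$. Its fixed points in
$W\{z\}$ form $W((z))$.

We can set $z_1=z_2$ in such a series, because only finitely many monomials
contribute to each monomial of the result. Taylor's formula therefore defines a
substitution $z_1=z_2+x$, with values in $W\{z_2,\dots,z_n\}[[x]]$. It carries
$\mu_1\mu_2$ to $\mu_2$. It is also injective. Indeed, once we fix the total
degree in $z_1,z_2$ and the monomial in the other variables, we are left with a
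finite sum. This sum is an analytic function, and so is determined by its
Taylor expansion.

\begin{definition}
A \emph{multivalued $V$-module} is a vector space $W$ with a linear map
$a\mapsto Y(a,z)$ from $V$ to $\Hom(W,W\{z\})$ such that $Y(\1,z)=1$ and, for
homogeneous $a,b$ and $N=\wt a+\wt b$,
\begin{gather}
(z_1-z_2)^N[Y(a,z_1),Y(b,z_2)]=0,\label{loc}\\
\big((z_1-z_2)^NY(a,z_1)Y(b,z_2)\big)\big|_{z_1=z_2+x}
=x^NY(Y(a,x)b,z_2).\label{ass}
\end{gather}
It is \emph{$G$-twisted} if $\mu Y(b,z)=Y(b,z)$ for all $b\in B$. For $g\in G$,
it is \emph{$g$-twisted} if $\mu Y(a,z)=Y(ga,z)$ for all $a\in V$.
\end{definition}

By \eqref{loc}, the product on the left of \eqref{ass} maps $W$ into
$W\{z_1,z_2\}$, so the substitution is defined. Submodules are the subspaces
stable under all coefficients of all $Y(a,z)$. A $g$-twisted module is
$G$-twisted, and a $G$-twisted module is a weak $B$-module.

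Our $g$-twisted modules are the weak twisted modules of Bakalov [Ba]; see also
[H]. Fixing the exponent $N$ is no restriction, by the commutator formula of
[Ba]. If $g$ has finite order we recover the usual weak twisted modules [L1],
up to the convention which interchanges $g$ and $g^{-1}$.

A tensor $T\in V_{h_1}\otimes\cdots\otimes V_{h_n}$ is called
\emph{homogeneous}, and its $n$ positions are called \emph{slots}. On a
multivalued module we set
\[
Y(a_1\otimes\cdots\otimes a_n)=Y(a_1,z_1)\cdots Y(a_n,z_n),\qquad
H(T)=\Pi\,Y(T),
\]
where
\[
\Pi=\prod_{i<j}(z_i-z_j)^{h_i+h_j}.
\]
When the slots are divided into two groups, $\Pi_\times$ denotes the product of
those factors of $\Pi$ which involve both groups.

\subsection{The action of $G$ on $V$}

We use the following two results. The first is stated in [DLM1] for compact
groups, and we apply it to a maximal compact subgroup of $G$.

\begin{theorem}\label{known}
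{\rm(1)} {\rm[DLM1]} Every irreducible $G$-module is isomorphic to a submodule
of some $V_h$.

\noindent
{\rm(2)} {\rm[L3]} For every $n$, the map $T\mapsto Y(T)\1$ is injective on
$V^{\otimes n}$.
\end{theorem}

For homogeneous $u,a\in V$ and $n=\wt u+\wt a-1$, define $\langle u,a\rangle$
by $u_{(n)}a=\langle u,a\rangle\1$. This pairing is $G$-invariant. Skew
symmetry gives $a_{(n)}u=(-1)^{n+1}\langle u,a\rangle\1$.

\begin{lemma}\label{dual}
{\rm(1)} If $u_1,\dots,u_d\in V_h$ are linearly independent, then some finite
linear combination of operators $a_{(n)}$ sends $u_1$ to $\1$ and
$u_2,\dots,u_d$ to $0$.

\noindent
{\rm(2)} For every irreducible $G$-submodule $U\subset V_h$ there are $h^*$ and
a $G$-submodule $U^*\subset V_{h^*}$ such that $\langle\ ,\ \rangle$ is a
perfect pairing of $U$ with $U^*$.
\end{lemma}

\begin{proof}
Let $0\ne u\in V_h$. Since $V$ is simple, the vectors $a_{(n)}u$ span $V$
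[LL, Section 4.5]. Taking components of weight $0$, we see that
$\langle u,\cdot\rangle\neq0$. The functionals $\langle u_i,\cdot\rangle$ are
therefore linearly independent, which gives (1). For (2), choose $h^*$ such
that the pairing of $U$ with $V_{h^*}$ is nonzero. Then $V_{h^*}$ maps onto the
dual of $U$, and this map splits because $G$ is reductive.
\end{proof}

Let $U$ and $U^*$ be as in the lemma, with dual bases $u_1,\dots,u_d$ and
$u^1,\dots,u^d$. Writing $\wedge$ for the alternating sum of tensor products,
set
\[
\xi=\sum_{i_1,\dots,i_d}(u_{i_1}\wedge\cdots\wedge u_{i_d})\otimes
u^{i_1}\otimes\cdots\otimes u^{i_d}\ \in\ U^{\otimes d}\otimes(U^*)^{\otimes d}.
\]
This tensor is $G$-invariant. We name its slots $p_1,\dots,p_d,q_1,\dots,q_d$.
In $v\otimes\xi$ the slot of $v$ is named $0$.

\begin{lemma}\label{cramer}
{\rm(1)} For $v\in U$ we have $v\otimes\xi=T_1+\cdots+T_d$, where $T_j$ is the
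product of the invariant tensor $\sum_iu_i\otimes u^i$ in the slots $0,q_j$
with a tensor in the remaining slots.

\noindent
{\rm(2)} Contracting $p_j$ with $q_j$ for all $j$ sends $\xi$ to $d!$.
\end{lemma}

\begin{proof}
Since $\dim U=d$, we have $v\wedge u_{i_1}\wedge\cdots\wedge u_{i_d}=0$.
Expansion along the first slot gives Cramer's rule
\[
v\otimes(u_{i_1}\wedge\cdots\wedge u_{i_d})
=\sum_{j=1}^du_{i_j}\otimes(u_{i_1}\wedge\cdots\wedge v\wedge\cdots\wedge
u_{i_d}),
\]
with $v$ in the place of $u_{i_j}$. Multiply by
$u^{i_1}\otimes\cdots\otimes u^{i_d}$ and sum over the indices. In the $j$-th
term the index $i_j$ occurs only in the slots $0$ and $q_j$, which proves (1).
In (2), each of the $d!$ sequences of distinct indices contributes $1$.
\end{proof}

\section{The monodromy of $G$-twisted modules}

In Subsection 3.1 we record some properties of products of vertex operators. In
Subsection 3.2 we show that every $G$-twisted module is a family of $g$-twisted
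modules parametrized by $g\in G$. Subsection 3.3 compares a $G$-twisted module
with its $B$-submodules.

\subsection{Products of vertex operators}

Let $W$ be a multivalued module and $T$ a homogeneous tensor. By \eqref{loc}, a
permutation of the slots and variables changes $H(T)$ only by a sign. Moving
each factor in turn to the right, we see that
$H(T)w\in W\{z_1,\dots,z_n\}$ for $w\in W$. By \eqref{ass},
\begin{equation}\label{pair}
H(a_1\otimes\cdots\otimes a_n)\big|_{z_{n-1}=z_n+x}
=\Pi\big|_{z_{n-1}=z_n+x}\,
Y\big(a_1\otimes\cdots\otimes a_{n-2}\otimes Y(a_{n-1},x)a_n\big),
\end{equation}
where the last slot on the right carries the variable $z_n$. At $x=0$ the last
two fields are replaced by the scalar $\langle a_{n-1},a_n\rangle$.

\begin{lemma}\label{basic}
Let $W$ be a $G$-twisted module.

\noindent
{\rm(1)} If $u_1,\dots,u_d\in V_h$ are linearly independent and
$\sum_iY(u_i,z)w_i=0$ with $w_i\in W$, then all $w_i$ are zero.

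\noindent
{\rm(2)} If $T$ is the product of a $G$-invariant tensor in two slots $i,j$
with a tensor in the other slots, then $\mu_i\mu_jH(T)=H(T)$.

\noindent
{\rm(3)} On setting $z_{p_j}=z_{q_j}$ for all $j$, the operator $H(\xi)$
becomes a nonzero polynomial times the identity.

\noindent
{\rm(4)} If $M\subset W$ is a $B$-submodule, $m\in M$, and $T$ is a homogeneous
$G$-invariant tensor, then all coefficients of $Y(T)m$ lie in $M$.
\end{lemma}

\begin{proof}
(1) Applying $Y(a,z')$ and using \eqref{ass}, we get
$\sum_iY(a_{(n)}u_i,z)w_i=0$ for all $a$ and $n$. Lemma \ref{dual} (1) gives
$w_1=0$, and similarly $w_i=0$ for each $i$.

(2) Moving the two fields to the right, we may assume that there are no other
slots. The substitution \eqref{pair} then produces only fields of $B$, and
these are fixed by $\mu$. Since the substitution is injective and carries
$\mu_i\mu_j$ to $\mu$, the claim follows.

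(3) Apply \eqref{pair} at $x=0$ to each of the $d$ pairs, and use Lemma
\ref{cramer} (2).

(4) We use induction on the number $n$ of slots. The case $n=1$ is clear.
Multiplying the last two slots of an invariant tensor gives invariant tensors
with $n-1$ slots. So the right side of \eqref{pair}, applied to $m$, has its
coefficients in $M$. Injectivity of the substitution for the space $W/M$ shows
that $H(T)m$ has its coefficients in $M$. Finally, multiplication by $\Pi$ is
injective on the iterated series in $(W/M)\{z_1\}\cdots\{z_n\}$.
\end{proof}

\subsection{The action of $\cO(G)$}

\begin{proposition}\label{family}
Let $W$ be a $G$-twisted module. There is a unique action of the algebra
$\cO(G)$ on $W$ which commutes with all vertex operators and satisfies
\[
\mu Y(a,z)=\sum_iY(a_i,z)f_i
\]
whenever $a,a_i\in V$, $f_i\in\cO(G)$ and $ga=\sum_if_i(g)a_i$ for all $g\in G$.
\end{proposition}

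\begin{proof}
Let $U\subset V_h$ be irreducible, and let $v\in U$ and $w\in W$. We first show
that
\begin{equation}\label{span}
\mu Y(v,z)w\in\sum_iY(u_i,z)W.
\end{equation}
Write $T_j=\sum_iu_i\otimes\eta_{ij}$ in Lemma \ref{cramer} (1). By Lemma
\ref{basic} (2), $\mu_0H(T_j)=\mu_{q_j}^{-1}H(T_j)$. Summing over $j$ gives
\[
\Pi_\times\,\big(\mu Y(v,z_0)\big)H(\xi)w
=\Pi_\times\sum_{i,j}Y(u_i,z_0)\,\mu_{q_j}^{-1}H(\eta_{ij})w,
\]
where $\Pi_\times$ joins the slot $0$ to the slots of $\xi$. Regard both sides
as series in the variables of $\xi$ with coefficients in $W\{z_0\}$. The
constant term of $\Pi_\times$ is a power of $z_0$, so $\Pi_\times$ can be
cancelled. Hence \eqref{span} holds when $w$ is replaced by any coefficient of
$H(\xi)w$. By Lemma \ref{basic} (3), $w$ is a finite linear combination of
these coefficients. This proves \eqref{span}.

By \eqref{span} and Lemma \ref{basic} (1), there are unique $X_i\in\End W$ with
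\begin{equation}\label{X}
\mu Y(v,z)=\sum_iY(u_i,z)X_i.
\end{equation}
The series $\mu Y(v,z)$ and $Y(u_i,z)$ are all local with $Y(a,z')$. So for
large $N$,
\[
(z-z')^N\sum_iY(u_i,z)[X_i,Y(a,z')]w=0 .
\]
We cancel $(z-z')^N$ as above and apply Lemma \ref{basic} (1). It follows that
$X_i$ commutes with all vertex operators. Any operator $X'$ with this property
also commutes with $\mu Y(v,z)$. Hence $\sum_iY(u_i,z)[X_i,X']=0$, and so
$[X_i,X']=0$. Thus the operators $X_i$, for all $U$ and $v$, generate a
commutative algebra $R$.

By Lemma \ref{basic} (1), the map $a\otimes X\mapsto Y(a,z)X$ is injective on
$V_h\otimes R$. So there is a unique graded $R$-linear endomorphism $\gamma$ of
$V\otimes R$ with $\mu Y(a,z)=Y(\gamma a,z)$. It fixes $B$ and preserves each
$U\otimes R$. Applying $\mu_1\mu_2$ to \eqref{ass} shows that
$\gamma(a_{(n)}b)=(\gamma a)_{(n)}\gamma b$. If $T\in V^{\otimes n}$ is
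$G$-invariant, the coefficients of $Y(T)\1$ lie in $B$ and are fixed by
$\gamma$. Theorem \ref{known} (2) now gives $\gamma^{\otimes n}T=T$.

Take $n=2$. If two homogeneous irreducible submodules of $V$ are dual to each
other, then $\gamma$ acts on them by mutually inverse transposed matrices.
Hence $\gamma$ acts on all copies of an irreducible $G$-module $\lambda$
through a single element $\gamma_\lambda\in GL(\lambda)(R)$. By Theorem
\ref{known} (1), $\gamma_\lambda$ is defined for every $\lambda$. The case
$n=3$ shows that these elements are compatible with all $G$-maps
$\lambda\otimes\lambda'\to\lambda''$. They therefore form a tensor automorphism
of the forgetful functor on $G$-modules. By Tannaka duality
[DM, Proposition 2.8], $\gamma$ is an element of $G(R)$, that is, an algebra
homomorphism $\cO(G)\to R$. This is the required action. It is unique by Lemma
\ref{basic} (1), since the matrix coefficients of $V$ span $\cO(G)$.
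\end{proof}

In particular, the quotient of $W$ by the maximal ideal of a point $g\in G$ is
a $g$-twisted module.

\begin{corollary}\label{simple}
An irreducible $G$-twisted module is $g$-twisted for some $g\in G$.
\end{corollary}

\begin{proof}
The module is cyclic, and so has countable dimension. By Dixmier's form of
Schur's lemma, $\cO(G)$ acts on it by scalars, that is, by evaluation at a
point $g$.
\end{proof}

\subsection{Submodules for $B$}

We call a regular map $f:G\to V_h$ a \emph{covariant} if $f(xgx^{-1})=xf(g)$
for all $x,g\in G$. If $f(g)=\sum_if_i(g)v_i$ with $f_i\in\cO(G)$, we set
$Y(f,z)=\sum_iY(v_i,z)f_i$. On a $g$-twisted module this operator is
$Y(f(g),z)$.

\begin{lemma}\label{cov}
Every $B$-submodule $M$ of a $G$-twisted module is stable under the
coefficients of $Y(f,z)$, for every covariant $f$.
\end{lemma}

\begin{proof}
By the Peter--Weyl theorem and Theorem \ref{known} (1), we may assume that
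$f(g)=\sum\langle gu,u'\rangle v$ for an invariant tensor
$T=\sum u\otimes u'\otimes v$ in $U\otimes U^*\otimes V_h$. Let $m\in M$. By
Lemma \ref{basic} (4), $H(T)m$ has its coefficients in $M$, and hence so does
$\mu_1H(T)m$. Set $z_1=z_2$ in the latter series. By Proposition \ref{family}
and \eqref{pair}, the result is a power of $z_2-z_3$ times $Y(f,z_3)m$.
\end{proof}

An \emph{equivariant module} is a $G$-twisted module $W$ with a rational action
of $G$ such that $xY(a,z)x^{-1}=Y(xa,z)$ for $x\in G$ and $a\in V$. Morphisms
are required to commute with $G$ and with the vertex operators.

\begin{proposition}\label{ff}
{\rm(1)} If $W$ is equivariant and $M\subset W^G$ is a $B$-submodule, then the
$V$-submodule generated by $M$ is equivariant, and its space of invariants is
$M$.

\noindent
{\rm(2)} The functor $W\mapsto W^G$ from equivariant modules to weak
$B$-modules is exact and fully faithful.
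\end{proposition}

\begin{proof}
The submodule in (1) is spanned by the coefficients of the series $Y(T)m$ with
$m\in M$. Projecting to the invariants replaces $T$ by its invariant component.
So (1) follows from Lemma \ref{basic} (4).

The functor is exact because $G$ is reductive. Suppose $W\neq0$. Then $W$
contains an irreducible $G$-submodule dual to some $U\subset V_h$. If
$w^1,\dots,w^d$ is its basis dual to $u_1,\dots,u_d$, the series
$\sum_iY(u_i,z)w^i$ has invariant coefficients. It is nonzero by Lemma
\ref{basic} (1). Thus $W^G\neq0$. Consequently the functor is faithful, and a
morphism which is bijective on invariants is an isomorphism.

Now let $\alpha:W_1^G\to W_2^G$ be a $B$-homomorphism, and let
$W\subset W_1\oplus W_2$ be generated by its graph. By (1), the projection
$W\to W_1$ is bijective on invariants, so it is an isomorphism. The composite
$W_1\cong W\to W_2$ extends $\alpha$.
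\end{proof}

\section{Correlation functions of a $V^G$-module}

In this section $M$ is a grading restricted $B$-module and
$M'=\bigoplus_nM(n)^*$. We embed $M$ in a $G$-twisted module. Subsection 4.1
constructs a $G$-twisted module whose elements are systems of functions. In
Subsection 4.2 we attach a system of formal power series to each $m\in M$. In
Subsection 4.3 we show that these series are functions of the required kind.

\subsection{A module of amplitudes}

Let $\cE_n$ be the ring of finite linear combinations of the monomials
$\prod_iz_i^{s_i}(\log z_i)^{k_i}$. Taylor expansion at $(1,\dots,1)$ embeds
$\cE_n$ in $\C[[z_1-1,\dots,z_n-1]]$. We call a power series
\emph{$D_i$-finite} if it is annihilated by a nonzero polynomial in $D_i$. The
elements of $\cE_n$ are exactly the series which are $D_i$-finite for every
$i$, as one sees by using the variables $\log z_i$.

An \emph{amplitude} $F$ assigns an element $F(m';T)\in\Pi^{-1}\cE_n$ to each
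$m'\in M'$ and each homogeneous tensor $T$ with $n\geq0$ slots. The assignment
is linear in $m'$ and in $T$, and satisfies the following conditions.
\begin{enumerate}
\item[(A1)] $F$ is invariant under simultaneous permutations of slots and
variables, and $F(m';\1\otimes T)=F(m';T)$.
\item[(A2)] Substituting $z_1=z_2+x$ in $F(m';a\otimes b\otimes T)$ and
expanding in $x$ gives $F(m';Y(a,x)b\otimes T)$.
\item[(A3)] For each homogeneous $a$ there are a finite set $S\subset\C$ and an
integer $\kappa$ such that, for all $m'$ and $T$, the element
$\Pi\,F(m';a\otimes T)$ involves $z_1^s(\log z_1)^k$ only for $s\in S+\N$ and
$k\le\kappa$. If $a\in B$, one can take $S\subset\Z$ and $\kappa=0$.
\end{enumerate}
Let $\cC$ be the space of amplitudes. The group $G$ acts on it by
$(xF)(m';T)=F(m';x^{-1}T)$.

For homogeneous $a\in V$, define $(Y(a,z)F)(m';T)$ to be $F(m';a\otimes T)$,
where $z$ is the variable of the slot of $a$ and each $(z-z_i)^{-1}$ is
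expanded in nonnegative powers of $z$.

\begin{proposition}\label{amp}
The space $\cC$ is a $G$-twisted module, and $xY(a,z)x^{-1}=Y(xa,z)$ on $\cC$
for $x\in G$.
\end{proposition}

\begin{proof}
By (A3) we can write $Y(a,z)F=\sum F_{s,k}z^s(\log z)^k$ with $s\in S+\N$ and
$k\le\kappa$. The values of $F_{s,k}$ lie in $\Pi^{-1}\cE_n$. Expansion in $z$
commutes with the operations on the other variables in (A1) and (A2), so
$F_{s,k}$ satisfies these two conditions. Let $j$ be the largest integer with
$s-j\in S+\N$. Passing from $\Pi F$ to $\Pi F_{s,k}$ lowers the exponent of
$z_i$ by an integer at most $\wt a+h_i+j$, and introduces no logarithms. This
bound does not depend on $m'$ or on the other slots. So $F_{s,k}$ satisfies
(A3), and $Y(a,z)F\in\cC\{z\}$.

The series $(Y(a,z)Y(b,z')F)(m';T)$ is the expansion of
$F(m';a\otimes b\otimes T)$ in the region $|z'|\ll|z|\ll|z_i|$. Multiplication
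by $(z-z')^{\wt a+\wt b}$ removes the pole at $z=z'$, after which the order of
expansion in $z$ and $z'$ does not matter. Thus (A1) gives $Y(\1,z)=1$ and
\eqref{loc}, and (A2) gives \eqref{ass}. The last sentence of (A3) shows that
$\cC$ is $G$-twisted. The compatibility with $G$ follows from the definitions.
\end{proof}

\subsection{Invariant groups of fields}

Let $\rho:V\to B$ be the $G$-invariant projection. It satisfies
$\rho(b_{(n)}v)=b_{(n)}\rho(v)$ for $b\in B$. For a homogeneous tensor $T$ the
series $H(T)\1$ lies in $V[[z_1,\dots,z_n]]$. Let $P(T)$ be this series with
each $z_i$ replaced by $z_i-1$. For $m\in M$ and $m'\in M'$ we define
\[
\phi_m(v)=\langle m',Y_M(\rho v,1)m\rangle,\qquad
\Phi_m(T)=\phi_m(P(T))\in\C[[z_1-1,\dots,z_n-1]],
\]
suppressing $m'$ from the notation, and we put
\[
F_m(m';T)=\Pi^{-1}\Phi_m(T).
\]
The system $F_m$ is $G$-invariant. It satisfies (A1) and (A2) as identities of
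formal series, by \eqref{loc} and \eqref{pair} for the module $V$.

Let $\eta\in V_{h_1}\otimes\cdots\otimes V_{h_r}$ be $G$-invariant, with
$r\geq1$. Let $\Pi_\eta$ be the polynomial $\Pi$ for its $r$ slots, and set
$e=\deg\Pi_\eta-\sum_ih_i$. Evaluating $H(\eta)\1$ at $(x_1,\dots,x_{r-1},0)$
gives a series
\[
C=\sum_\alpha c_\alpha x^\alpha,\qquad c_\alpha\in B,\quad
\wt c_\alpha=|\alpha|-e.
\]
For the slots of $\eta$ we use the coordinates $y=z_r$ and $t_i=z_i/y-1$, and we
put $x_i=yt_i=z_i-y$. In these coordinates
\[
y\,\partial/\partial y=D_1+\cdots+D_r.
\]
We decompose $Y_M(C,y)=\sum_{j\in\Z}K_j$, where $K_j$ lowers the degree in $M$
by $j$. Then $K_j$ is $y^{e-j}$ times a power series in the $t_i$.

\begin{lemma}\label{cluster}
Let $m\in M(\ell)$ and $m'\in M(\ell')^*$, and let $T$ be a homogeneous tensor.
Let $\Pi_\times$ join the slots of $\eta$ to those of $T$. Then
$\Phi_m(\eta\otimes T)$ is a Laurent polynomial in $y$ with exponents between
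$e-\ell$ and $e+\ell'+\deg\Pi_\times$, whose coefficients are power series in
the $t_i$ and in $z_i-1$ for $i>r$. Moreover,
\begin{equation}\label{expand}
\Phi_m(\eta\otimes T)=\Pi_\times\sum_{j\le\ell}\Phi_{K_jm}(T).
\end{equation}
\end{lemma}

\begin{proof}
Repeated use of weak associativity in $V$ gives
\begin{equation}\label{iterate}
P(\eta\otimes T)=\Pi_\times\,Y(C,y-1)P(T);
\end{equation}
see [R, Section 3.1]. Both sides are read as power series in the $t_i$ and in
$z_i-1$ for $i>r$, with coefficients in $V((y-1))$.

Let $b\in B_h$ and $v\in V$. By the Jacobi identity for $M$, the series
\[
\phi_m(Y(b,y-1)v)=\langle m',Y_M(Y(b,y-1)\rho v,1)m\rangle
\]
is the expansion at $y=1$ of a rational function $f_{b,v}$ with poles at most
at $0$, $1$ and $\infty$. The expansion of $f_{b,v}$ at $0$ is
$\phi_{Y_M(b,y)m}(v)$, which is $O(y^{-h-\ell})$. Its expansion at $\infty$ is
$\langle m',Y_M(b,y)Y_M(\rho v,1)m\rangle$, which is $O(y^{-h+\ell'})$.

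Now fix a monomial in the $t_i$ and in $z_i-1$ for $i>r$. By \eqref{iterate},
its coefficient in $\Phi_m(\eta\otimes T)$ is a finite sum of functions
$y^{|\alpha|}f_{c_\alpha,v}$, each multiplied by a polynomial in $y$ of degree
at most $\deg\Pi_\times$. This sum is regular at $y=1$, because
$\Phi_m(\eta\otimes T)$ is a power series. It is therefore a Laurent polynomial
in $y$. Since $|\alpha|-\wt c_\alpha=e$, the estimates at $0$ and $\infty$ give
the stated range of exponents. Expanding at $0$ gives \eqref{expand}.
\end{proof}

\subsection{The differential equations}

Fix an irreducible $U\subset V_h$, a vector $v\in U$, a homogeneous tensor $T$
and $m'\in M(\ell')^*$. Let $m\in M(\ell)$. We study $\Phi_m(v\otimes T)$ by
means of $\Phi_m(v\otimes\xi\otimes T)$. The variables of the slots of $\xi$
will be called \emph{auxiliary}.

Apply Lemma \ref{cluster} to the invariant pair in the slots $0,q_j$ of the
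tensor $T_j$ of Lemma \ref{cramer}. For a pair we have $e=0$. It follows that,
for some integer $N\geq0$ independent of $m\in M(\ell)$, the operator
\[
Q=\prod_{j=1}^d\ \prod_{\nu=-\ell}^{N}(D_0+D_{q_j}-\nu)
\]
annihilates $\Phi_m(v\otimes\xi\otimes T)$.

Next apply Lemma \ref{cluster} to $\eta=\xi$. From now on $e$, $y$ and $K_j$
refer to this choice. Write $\Pi_\times=\sum_{j\ge0}\Pi^{(j)}$, where
$\Pi^{(j)}$ is homogeneous of degree $j$ in the auxiliary variables. Up to sign,
$\Pi^{(0)}$ is $z_0^{n_0}$ times a monomial in the variables of $T$, where
$n_0=d(3h+h^*)$ depends only on $U$ and $U^*$. By \eqref{expand}, the component
of degree $e$ in $y$ of $\Phi_m(v\otimes\xi\otimes T)$ is, up to sign,
\[
X_m=\sum_{j=0}^{\ell}\Pi^{(j)}\,\Phi_{K_jm}(v\otimes T).
\]
The operator $Q$ commutes with $y\,\partial/\partial y$, which is the sum of the
auxiliary $D_i$. Hence
\begin{equation}\label{QX}
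QX_m=0.
\end{equation}

Finally set $z_{p_j}=z_{q_j}$ for all $j$. By Lemma \ref{basic} (3) for the
module $V$, the series $C$ becomes a nonzero polynomial times $\1$. So $K_0$
becomes a nonzero polynomial times the identity, and the other $K_j$ become
zero. Let $\Lambda$ denote this restriction followed by the extraction of a
suitable multiple of a Taylor coefficient in the auxiliary variables, chosen so
that $\Lambda K_0=1$. Then
\begin{equation}\label{LX}
\Lambda X_m=\Psi_m,\qquad\text{where}\quad\Psi_m=\Pi^{(0)}\Phi_m(v\otimes T).
\end{equation}
The operation $\Lambda$ commutes with $D_0$.

\begin{proposition}\label{finite}
For all $m\in M$, $m'\in M'$ and all homogeneous tensors $T$ with $n$ slots, the
series $\Phi_m(T)$ lies in $\cE_n$.
\end{proposition}

\begin{proof}
By symmetry and linearity, it is enough to show in the situation above that
$\Phi_m(v\otimes T)$ is $D_0$-finite. We use induction on $\ell$. Write
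$Q=\sum_{i=0}^{r}D_0^iQ_i$, where the $Q_i$ are polynomials in the $D_{q_j}$
and $Q_r=1$. Put $A_i=\Lambda(Q_iK_0)\in\End M(\ell)$. Applying $\Lambda$ to
\eqref{QX} gives
\begin{equation}\label{ode}
D_0^r\Psi_m+\sum_{i<r}D_0^i\Psi_{A_im}=\Theta_m\qquad(m\in M(\ell)),
\end{equation}
where $\Theta_m$ comes from the terms of $X_m$ with $j>0$. It is a finite sum
of series obtained from the $\Phi_{m_1}(v\otimes T)$, with $m_1$ of degree less
than $\ell$, by multiplying by polynomials and applying powers of $D_0$. So
$\Theta_m$ is $D_0$-finite by induction, and it is zero if $\ell=0$.

Since $M(\ell)$ is finite dimensional, \eqref{ode} is a finite linear system.
Its matrix is $D_0^r+\sum_{i<r}A_iD_0^i$, whose determinant is a monic
polynomial in $D_0$. Multiplying by the adjugate matrix, we see that this
determinant sends each $\Psi_m$ to a $D_0$-finite series. Thus $\Psi_m$ is
$D_0$-finite. As $\Pi^{(0)}$ is a monomial, so is $\Phi_m(v\otimes T)$.
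\end{proof}

The order of the system \eqref{ode} depends on $T$ and $m'$. To obtain the
uniform bounds required in (A3) we use \eqref{QX} once more.

\begin{proposition}\label{embed}
For each $m\in M$ the system $F_m$ is an amplitude. The map $m\mapsto F_m$ is
an injective $B$-homomorphism from $M$ to $\cC^G$.
\end{proposition}

\begin{proof}
Let $m\in M(\ell)$. In view of Proposition \ref{finite}, only (A3) remains to
be checked. For $a\in B$ it follows from Lemma \ref{cluster} with $r=1$. In
general we may assume that $a=v\in U$ as above.

The matrix coefficients of $K_j$ on $M(\ell)$ are series of the form
$\Phi_{m_1}(\xi)$, so they lie in $\cE_{2d}$ by Proposition \ref{finite}. There
are finitely many of them with $0\le j\le\ell$. Choose a nonzero polynomial
$\pi$ such that, for every $i$, the operator $\pi(D_{q_i})$ annihilates their
products with all monomials of degree at most $\ell$ in the auxiliary
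variables. Then $\pi$ does not depend on $T$ or $m'$, and $\pi(D_{q_i})X_m=0$
for all $i$.

The operator $\pi(\nu-D_0)-\pi(D_{q_i})$ is divisible by $D_0+D_{q_i}-\nu$. So
\eqref{QX} implies
\[
\prod_{\nu=-\ell}^{N}\pi(\nu-D_0)^d\,X_m=0.
\]
By \eqref{LX}, the same operator annihilates $\Psi_m$. Hence the exponents of
$z_0$ in $\Phi_m(v\otimes T)$ lie in $S+\N$, where
\[
S=\{-\ell-n_0-\beta\mid\pi(\beta)=0\}.
\]
Every root of the polynomial $\prod_\nu\pi(\nu-s)^d$ in $s$ has multiplicity at
most $d\deg\pi$. So the powers of $\log z_0$ which occur are less than
$d\deg\pi$. This proves (A3).

For $b\in B$, equation \eqref{expand} with $\eta=b$ says that
$Y(b,z)F_m=F_{Y_M(b,z)m}$. The value of $F_m$ on the tensor with no slots is
$\langle m',m\rangle$, so the map is injective.
\end{proof}

\section{The structure of the category of $V^G$-modules}

We now combine Sections 3 and 4. Subsection 5.1 describes all grading
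restricted $V^G$-modules. Subsection 5.2 classifies the irreducible ones in
terms of twisted modules, and makes the result explicit when $V$ is
$C_2$-cofinite and the Lie algebra of $G$ acts by inner derivations.

\subsection{An equivalence of categories}

Recall from Proposition \ref{family} that an equivariant module is a module
over $\cO(G)$ whose fibre at $g$ is a $g$-twisted $V$-module.

\begin{theorem}\label{equiv}
Let $V$ be a simple vertex operator algebra of CFT type and $G$ a reductive
group of automorphisms of $V$. The functor $W\mapsto W^G$ is an equivalence
from the category of equivariant modules $W$ for which $W^G$ is grading
restricted to the category of grading restricted $V^G$-modules.
\end{theorem}

\begin{proof}
The functor is fully faithful by Proposition \ref{ff} (2). Given $M$, identify
it with its image in $\cC^G$ by Proposition \ref{embed}, and let $I(M)$ be the
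$V$-submodule of $\cC$ which it generates. Then $I(M)$ is a sum of
$G$-equivariant images of finite dimensional spaces
$V_{h_1}\otimes\cdots\otimes V_{h_n}$. So $G$ acts on it rationally, and it is
an equivariant module by Proposition \ref{amp}. Proposition \ref{ff} (1) gives
$I(M)^G=M$.
\end{proof}

\subsection{Classification of irreducible modules}

\begin{theorem}\label{main}
Let $V$ be a simple vertex operator algebra of CFT type and $G$ a reductive
group of automorphisms of $V$.

\noindent
{\rm(1)} Every irreducible ordinary $V^G$-module $M$ is isomorphic to a
submodule of an irreducible weak $g$-twisted $V$-module for some $g\in G$.

\noindent
{\rm(2)} If $M$ embeds in a $g$-twisted module and in a $g'$-twisted module,
then $g$ and $g'$ are conjugate in $G$.

\noindent
{\rm(3)} Let $g$ be semisimple, with centralizer $Z$ in $G$. Restriction is a
bijection from the isomorphism classes of irreducible ordinary $V^Z$-modules
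which embed in $g$-twisted $V$-modules to the isomorphism classes of
irreducible ordinary $V^G$-modules attached to the conjugacy class of $g$.
\end{theorem}

\begin{proof}
(1) Choose $0\ne m\in M$. Since $M$ is irreducible, $m$ generates $I(M)$ as a
$V$-module. By Zorn's lemma, $I(M)$ has an irreducible quotient $W$, and the
image of $m$ in $W$ is nonzero. So the $B$-homomorphism $M\to W$ is injective.
By Corollary \ref{simple}, $W$ is $g$-twisted for some $g\in G$.

(2) Let $W$ and $W'$ be the two twisted modules, and embed $M$ diagonally in
the $G$-twisted module $W\oplus W'$. Let $f$ be a covariant and $0\ne m\in M$.
By Lemma \ref{cov}, the pair
\[
\big(Y_W(f(g),z)m,\ Y_{W'}(f(g'),z)m\big)
\]
has its coefficients in the diagonal copy of $M$. So one entry vanishes exactly
when the other does. By Lemma \ref{basic} (1), $f(g)=0$ if and only if
$f(g')=0$.

The ideal of functions vanishing on the conjugacy class of $g$ is a sum of
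irreducible $G$-modules. Let $E$ be one of them. Evaluation is an equivariant
map from $G$ to the dual of $E$, and by Theorem \ref{known} (1) we may regard
it as a covariant. It vanishes at $g$, and hence at $g'$. Thus $g'$ lies in the
closure of the class of $g$. By symmetry the two classes have the same closure,
so they are equal.

(3) The class of $g$ is closed in $G$ and isomorphic to $G/Z$. Given a
homogeneous $v\in V^Z$, the map $xgx^{-1}\mapsto xv$ on this class therefore
extends to a regular map on $G$. Projecting to the invariants, we obtain a
covariant $f$ with $f(g)=v$. By Lemma \ref{cov}, every $V^G$-submodule of a
$g$-twisted module is a $V^Z$-submodule. Applying this to graphs, we see that
every $V^G$-isomorphism between two such submodules is a $V^Z$-isomorphism. So
restriction preserves irreducibility and is injective on isomorphism classes.

Finally, if $M$ lies in an $xgx^{-1}$-twisted module, then the vertex operators
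$Y(xa,z)$ make the same space a $g$-twisted module, with the same action of
$V^G$. This proves surjectivity.
\end{proof}

To make part (1) explicit we use Li's operator [L1], in the logarithmic form of
[H]. For $J\in V_1$ set
\[
\Delta(J,z)=\exp\Big(J_{(0)}\log z+\sum_{n\ge1}\frac{(-1)^{n-1}}{n}J_{(n)}z^{-n}\Big).
\]
The operators $J_{(n)}$ with $n\geq0$ commute with each other, and the
commutator formula gives
\[
\Delta(J,z)Y(a,x)=Y(\Delta(J,z+x)a,x)\Delta(J,z).
\]
Hence, if $W$ is a multivalued module, the operators $Y(\Delta(J,z)a,z)$ define
another multivalued module $W^J$ on the same space. We have $(W^J)^{-J}=W$, so
$W$ and $W^J$ have the same submodules. If $J_{(0)}$ lies in the Lie algebra of
$G$, $\sigma J=J$ and $W$ is $\sigma$-twisted, then $W^J$ is twisted by
$\sigma\exp(2\pi\sqrt{-1}J_{(0)})$.

\begin{corollary}\label{inner}
Assume in addition that $V$ is $C_2$-cofinite and that every element of the Lie
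algebra of $G$ acts as $J_{(0)}$ for some $J\in V_1$. Then every irreducible
ordinary $V^G$-module is a submodule of some $W^J$. Here $W$ is an irreducible
ordinary $\sigma$-twisted $V$-module, $\sigma\in G$ has finite order, and
$J\in V_1$ is fixed by $\sigma$, with $J_{(0)}$ in the Lie algebra of $G$.
\end{corollary}

\begin{proof}
Let $W_1$ be an irreducible $g$-twisted module containing the given module. The
Zariski closure of the group generated by $g$ is commutative. It is the product
of a finite group and its identity component, on which the exponential map is
surjective. So $g=\sigma\exp(2\pi\sqrt{-1}X)$, where $\sigma$ has finite order
and commutes with $X$. Choose $J$ with $J_{(0)}=X$. After averaging over the
powers of $\sigma$ we may assume that $\sigma J=J$, and then $gJ=J$. Now
$W=W_1^{-J}$ is an irreducible weak $\sigma$-twisted module, and $W_1=W^J$. For
a $C_2$-cofinite vertex operator algebra and an automorphism of finite order,
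every irreducible weak twisted module is ordinary [Y].
\end{proof}

\begin{remark}
The hypotheses of Corollary \ref{inner} hold for $V=V_L$, with $L$ any positive
definite even lattice, and for any reductive $G$, by the description of
$\mathrm{Aut}(V_L)$ in [DN3]. For $L$ of rank one and
$G=\langle\theta\rangle$, the corollary says that every irreducible ordinary
$V_L^+$-module lies in an irreducible $V_L$-module or in an irreducible
$\theta$-twisted $V_L$-module, as was shown in [DN2]. For $G=O_2(\C)$ it gives
the corresponding statement for $M(1)^+$, in agreement with the list in [DN1].
\end{remark}

\end{document}
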